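# The Morita equivalence classes of tame blocks

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify the blocks of finite groups with semidihedral defect groups up to Morita equivalence, both in characteristic 2 and over a discrete valuation ring. There are six classes for each defect group of order at least 32, and eight for order 16. We also show that every block with generalised quaternion defect groups is Morita equivalent to a principal block. This completes the classification of tame blocks. A by-product is the decomposition matrix of the 2-block of defect 4 of the Monster.

## 1. Introduction

Let $\mathcal O$ be a complete discrete valuation ring with fraction field $K$ of characteristic 0 and algebraically closed residue field $k$ of characteristic 2. A bar denotes reduction to $k$. Fix $n\ge4$ and put $t=2^{n-2}$. We assume that $\mathcal O$ contains a primitive $2t$-th root of unity, so that $K$ splits the tame blocks of defect $n$.

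### Previous results

Erdmann [Er] gave a list of algebras containing the basic algebra of every tame block, and Holm [Ho] studied their derived equivalences. Eisele removed the unknown scalars in the dihedral case [E1], and treated quaternion blocks with three simple modules over $\mathcal O$ [E2]. Macgregor [Mac] excluded several families, which completed the dihedral case and the quaternion case with three simple modules. Principal semidihedral blocks were classified in [KLS].

Eaton, Eisele, Kessar, Linckelmann and Schaeffer Fry [EEKLS] recently proved Donovan's conjecture for quaternion defect groups, using the classification of finite simple groups (CFSG). They obtained a list containing all the Morita classes. A general proof of Donovan's conjecture has since been announced [OA]; that is a finiteness statement.

The following problems remained.

1. For semidihedral blocks with two simple modules, each decomposition matrix allowed two algebras over $k$. Over $\mathcal O$, the results of Lange [La] left open even the finiteness of the number of classes; see [EEKLS, §3].
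2. For three simple modules, [Mac] could not separate the pairs $\{SD(3B)_1,SD(3D)\}$, $\{SD(3A)_1,SD(3C)_{2,2}\}$ and $\{SD(3B)_2,SD(3C)_{2,1}\}$.
3. The quaternion list in [EEKLS] was not known to be irredundant, or to consist of blocks Morita equivalent to principal blocks.

We settle all three.

### New results

**Theorem A.** *A block of $\mathcal OG$ with semidihedral defect group $D$ of order $2^n$ is Morita equivalent over $\mathcal O$ to exactly one of the following blocks. The same holds over $k$.*

| Block | Condition | Erdmann's family |
|---|---|---|
| $\mathcal OD$ | | local |
| $B_0(\mathrm{PGL}_2^*(q^2))$ | $(q^2-1)_2=2t$ | $SD(2A)_2$ |
| $B_0(\mathrm{GU}_2(q))$ | $(q-1)_2=t$ | $SD(2A)_1$ |
| $B_0(\mathrm{GL}_2(q))$ | $(q+1)_2=t$ | $SD(2B)_2$ |
| $B_0(\mathrm{PSU}_3(q))$ | $(q-1)_2=t$ | $SD(3A)_1$ |
| $B_0(\mathrm{PSL}_3(q))$ | $(q+1)_2=t$ | $SD(3D)$ |
| a faithful block of $3.M_{10}$ | $n=4$ | $SD(2B)_1$ |
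| the block of defect 4 of the Monster | $n=4$ | $SD(3B)_2$ |

Here $B_0$ denotes the principal block, and $\mathrm{PGL}_2^*(q^2)$ is the extension $\mathrm{PSL}_2(q^2).2$ with semidihedral Sylow 2-subgroups. Each row is a single class, independent of $q$.

In particular, the simple modules in the Monster's block have dimensions
$$5514132424881463208443904,\quad 9416031858681585751556096,\quad 114642353734339885436764160.$$

**Theorem B.** *Let $D$ be semidihedral or generalised quaternion. Two blocks with defect group $D$, two simple modules and the same decomposition matrix are Morita equivalent over $\mathcal O$.*

For quaternion $D$ the proof does not use CFSG. For semidihedral $D$ it uses CFSG only through Macgregor's exclusion of the family $SD(2B)_4$.

**Corollary C.** *A block with generalised quaternion defect group $D$ of order $2^n\ge16$ is Morita equivalent over $\mathcal O$ to the principal block of exactly one of the following:*

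- *$D$;*
- *$\mathrm{SL}_2(q)$ with $(q-1)_2=2t$, or with $(q+1)_2=2t$;*
- *the double cover $2.\mathrm{PGL}_2(q)$ having quaternion Sylow 2-subgroups, with $(q-1)_2=t$, or with $(q+1)_2=t$;*
- *$2.A_7$, if $n=4$.*

*Over $k$, every tame block is Morita equivalent to a principal block, except for those in the last two classes of Theorem A.*

Our comparison of lifts through their centres and derived equivalences follows Eisele [E1, E2]. The new ingredient in Theorem B is to compute the determinants of one element of $D$ on the simple modules of the split source algebra. These determinants fix the parameter that the centre does not detect.

## 2. Preliminaries

Let $B$ be a non-nilpotent block of $\mathcal OG$ with defect group $D$ of order $2^n$. We assume that $D$ is semidihedral, or that $D$ is quaternion and $l(B)=2$. Let $\langle x\rangle$ be the cyclic maximal subgroup of $D$. Put $z=x^t$ and $U=\langle x\rangle\setminus\langle z\rangle$.

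### Decomposition matrices

By [Ol, Er], there are vectors $f_1,f_2,f_3\in\mathbb Z^{l(B)}$ such that the rows of the decomposition matrix are, up to sign:

- $(f_3\pm f_1\pm f_2)/2$, for the four characters of height zero;
- $f_3$, for each of the $t-1$ characters of height one, which we call *exceptional*;
- $f_2$, for one character $\omega$ of height $n-2$, which is absent when $f_2=0$.

After removing $SD(2B)_4$ and $SD(3H)$, which do not occur [Mac], the possibilities are as follows. Presentations of these algebras are collected in [Bl].

| Case | Family | $f_1$ | $f_2$ | $f_3$ |
|---|---|---|---|---|
| I, type A | $SD(2A)_2$ | $(0,1)$ | $0$ | $(2,1)$ |
| I, type B | $SD(2B)_1$ | $(2,1)$ | $0$ | $(0,1)$ |
| II, type A | $SD(2A)_1$, $Q(2A)$ | $0$ | $(0,1)$ | $(2,1)$ |
| II, type B | $SD(2B)_2$, $Q(2B)_1$ | $0$ | $(2,1)$ | $(0,1)$ |
| III | $SD(3A)_1$ | $(0,1,0)$ | $(0,0,1)$ | $(2,1,1)$ |
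| III | $SD(3C)_{2,2}$ | $(1,-1,0)$ | $(0,0,1)$ | $(1,1,1)$ |
| III | $SD(3B)_1$, $SD(3D)$ | $(2,1,1)$ | $(0,0,1)$ | $(0,1,0)$ |
| III | $SD(3B)_2$ | $(0,0,1)$ | $(2,1,1)$ | $(0,1,0)$ |
| III | $SD(3C)_{2,1}$ | $(1,-1,0)$ | $(1,1,1)$ | $(0,0,1)$ |

### Subsections

We use the fusion analysis of [Ol]. In Cases I and II the hyperfocal subgroup $H$ has index 2 in $D$. It is dihedral in Case I and quaternion in Case II. Choose $w\in D\setminus(H\cup\langle x\rangle)$. Then $w$ is an involution in Case II with $D$ semidihedral, and has order 4 otherwise.

The subsections $(u,b_u)$ are represented by $1$, $z$, the $D$-classes in $U$, and, in Cases I and II, $w$.

- For $u\in U$, the block $b_u$ has Cartan matrix $(2t)$.
- The block $b_w$ has Cartan matrix $(4)$.
- In Case I, $b_z$ has Cartan matrix $(4t)$. Otherwise $b_z$ belongs to Case II, so its Cartan determinant is $8t$.

When $l(b_u)=1$, we write $d^u\in K\mathrm{Irr}(B)$ for the column of generalised decomposition numbers.

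### The source algebra

Let $A=iBi$ be a source algebra, and regard $D$ as a subgroup of $A^\times$. For $\chi\in\mathrm{Irr}(B)$, let $\chi_A$ be the corresponding character of $A$. We use two standard facts [Li]:

- the 2-part of $\chi_A(1)$ is $2^{\mathrm{ht}(\chi)}$;
- if $l(b_u)=1$, then $\chi_A(u)=m_ud^u_\chi$ for an integer $m_u$ independent of $\chi$.

Since $\chi_A(u)$ and $\chi_A(1)$ have the same image in $k$, the integer $m_u$ is odd, and $d^u_\chi$ is a unit exactly when $\chi$ has height zero. In particular, the integral column $d^w$, which has norm 4, is $\pm1$ at the height zero characters and zero elsewhere.

In Cases I and II, Puig's hyperfocal subalgebra [P2] gives a $\mathbb Z/2$-grading $A=A^+\oplus A^-$ with $H\subset A^+$ and $D\setminus H\subset A^-$. Let $\sigma$ be the automorphism acting as $\pm1$ on $A^\pm$, and let $\lambda$ be the nontrivial character of $D/H$. As $\sigma$ is trivial modulo 2, it preserves decomposition rows. Moreover
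$$d^u_{\chi\circ\sigma}=\lambda(u)d^u_\chi\qquad(u\in U\cup\{w\}).\tag{1}$$
Hence $\sigma$ interchanges any two height zero characters with the same row.

For $u\in U$, orthogonality shows that the class function $\frac1{2t}\sum_\chi d^u_\chi\,\chi$ is $\mathcal O$-valued. It therefore defines an element $\zeta_u\in Z(B)$ whose eigenvalue at $\chi$ is
$$|G|\,d^u_\chi/(2t\,\chi(1)).\tag{2}$$
At height zero characters this lies in $2\mathcal O^\times$. Since $Z(B)$ is local, none of the eigenvalues is a unit. In Cases I and II, $\zeta_x$ is odd for the grading, by (1).

### Orders

A tilting complex over $\bar B$ lifts uniquely to a tilting complex over $B$, whose endomorphism ring $\Lambda$ is an order lifting the original endomorphism ring [Ri]. The order $\Lambda$ is symmetric. We identify its characters with those of $B$, and its centre $Z$ with $Z(B)$. Comparing dimensions shows that $Z\to Z(\bar\Lambda)$ is onto.

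Up to signs, the decomposition rows of $\Lambda$ arise from those of $B$ by a change of basis of $\mathbb Z^{l(B)}$. So they are again described by three vectors $f_j$.

For orthogonal primitive idempotents $e_j$ of $\Lambda$, put $\Lambda_{ij}=e_i\Lambda e_j$. Self-duality gives
$$\Lambda_{ji}=\{y\in K\Lambda_{ji}:\Lambda_{ij}\,y\subseteq\Lambda_{ii}\}.\tag{3}$$

## 3. The centre

The results of this section are of a classical kind; compare [Ol, CP]. We prove them because we need compatible labellings.

Let $\lambda_1,\dots,\lambda_4$ be the linear characters of $D$, with $\lambda_1,\lambda_2$ trivial on $x$. The letter $\psi$ denotes one of the $t-1$ irreducible characters of $D$ of degree 2. Put $c_u=\sum_{\theta\in\mathrm{Irr}(D)}\theta(u)\theta$.

**Lemma 1.** *After attaching signs to the characters of $B$, with a common sign on the exceptional ones, we can label the height zero characters by the $\lambda_j$ and the exceptional characters by the $\psi$ so that one of the following holds: $d^u=\pm c_u$ for all $u\in U$, or $d^u=\pm c_{uz}$ for all $u\in U$.*

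*Proof.* Let $v\in\langle x\rangle$ have order 4, and put $N=N_G(\langle v\rangle,b_v)$. As a block of $N$, the idempotent $b_v$ has defect group $D$. This block is nilpotent, since no automorphism of order 3 of a subgroup of $D$ containing $v$ normalises $\langle v\rangle$. By [BP], its characters can be labelled by $\mathrm{Irr}(D)$ so that its columns are $\pm c_u$.

For $u\in U$ we have $C_G(u)\le N$. By Frobenius reciprocity, induction to $G$ followed by projection to $B$ sends $c_u$ to $\pm d^u$. It therefore gives an isometry $\iota:\Gamma\to\mathbb Z\mathrm{Irr}(B)$, where $\Gamma$ is the lattice of virtual characters of $D$ vanishing off $U$. Its image is orthogonal to the columns at $1$, $z$ and $w$.

A vector of norm 2 in $\iota(\Gamma)$ is a difference of two exceptional characters. Indeed, it must be a difference of characters with equal rows, and for $\chi$ of height zero $\chi-\chi\circ\sigma$ is not orthogonal to $d^w$.

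Put $\mu=\lambda_1+\lambda_2-\lambda_3-\lambda_4$. Since $\mu\equiv c_v\pmod{2\Gamma}$, we have $\iota(\mu)\equiv d^v\pmod2$. As $\iota(\mu)$ has norm 4, it is a signed sum of the four height zero characters.

For non-faithful $\psi$, the vector $\iota(\lambda_1+\lambda_2-\psi)$ has norm 3 and inner product 2 with $\iota(\mu)$. So it consists of two terms of $\iota(\mu)$ and one signed character of positive height. By the remark on norm 2, the first two terms do not depend on $\psi$, while the third terms are distinct and have a common sign. At these third terms $d^v$ equals $\pm2$. Since (2) is not a unit, they have height one.

For faithful $\psi,\psi'$, the vectors $\iota(\psi-\psi')$ are differences of exceptional characters. Their inner products force them to have the form $\epsilon(\chi_\psi-\chi_{\psi'})$, for a fixed sign $\epsilon$ and distinct characters $\chi_\psi$. By orthogonality, these characters differ from those already used.

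The elements considered span $K\Gamma$, so $\iota$ extends to a signed labelling. Finally, changing the sign of every faithful $\psi$ replaces $c_u$ by $c_{uz}$. ∎

**Proposition 2.** *Let $B,B'$ have the same defect group and belong to the same case. Let $\Lambda,\Lambda'$ be orders derived equivalent to them and described by the same vectors $f_j$. Then there are labellings as in Lemma 1 for which the resulting bijection of characters preserves decomposition rows and identifies $Z(\Lambda)$ with $Z(\Lambda')$. In Cases I and II it commutes with $\sigma$.*

*Proof.* Choose signs so that each $\psi$ has signed row $f_3$ and $\omega$ has signed row $f_2$. The signed rows of $\lambda_1,\lambda_2$ sum to $f_3$, as do those of $\lambda_3,\lambda_4$.

We may reorder within each pair. We may also exchange the pairs by multiplying all labels by $\lambda_3$, which changes the $c_u$ only by signs. So we may assume that the signed rows are
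$$\lambda_1,\lambda_2:\ \tfrac12\big(f_3\pm(f_1+f_2)\big),\qquad \lambda_3,\lambda_4:\ \tfrac12\big(f_3\pm(f_2-f_1)\big).$$

The lattice $L=\{(\chi(a))_\chi:a\in B\}$ is spanned over $\mathcal O$ by all the generalised decomposition columns. By self-duality of $B$, its centre consists of the diagonal matrices preserving $L$. It thus suffices to determine $L$ in the signed basis. The columns at $1$ and at $u\in U$ are already determined.

Orthogonality to these columns gives
$$d^w=\pm(\lambda_1-\lambda_2+\lambda_3-\lambda_4)\ \text{ in Case I},\qquad d^w=\pm(\lambda_1-\lambda_2-\lambda_3+\lambda_4)\ \text{ in Case II}.$$

The columns at $z$ are integral and orthogonal to all the others. In Case I this gives $d^z=\pm c_z$. In Cases II and III, the integral vectors orthogonal to the other columns have basis
$$\rho=\lambda_1-\lambda_2+\lambda_3-\lambda_4-2\omega,\qquad (c_z+\rho)/2.$$
The Gram determinant of this basis is $8t$, the Cartan determinant of $b_z$. So the columns at $z$ span this whole lattice, and $L$ is determined.

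Finally, by (1), $\sigma$ swaps height zero characters with equal rows, fixes $\omega$, and sends $\psi$ to $\lambda\psi$. ∎

## 4. Proof of Theorem B

We attach to $B$ a graded order $\Lambda$ of type B, and show that it is determined by $D$, the case, and the pair $(Z,\sigma)$.

### 4.1. The order $\Lambda$

We compose paths from left to right. Put $m=1$ in Case I and $m=2$ in Case II. Put $(r,s)=(t,m)$ in type A and $(r,s)=(m,t)$ in type B.

By [Er], the basic algebra of $\bar B$ is generated by a loop $\alpha$ at 0, arrows $\beta:0\to1$ and $\gamma:1\to0$, and a loop $\eta$ at 1, which is redundant in type A. Put $\xi=\gamma\alpha\beta$. The element $\alpha^2$ lies in the ideal generated by $e_1$, and
$$\alpha^2\beta=\gamma\alpha^2=\eta\xi=\xi\eta=0,\qquad \eta^s=\xi^r.$$
Furthermore:

- in Case I, $\gamma\beta=\beta\eta=\eta\gamma=0$;
- in Case II, $\gamma\beta=\eta^{s-1}$, $\beta\eta=\alpha\beta\xi^{r-1}$ and $\eta\gamma=\xi^{r-1}\gamma\alpha$.

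The corner algebra $R$ at vertex 1 is generated by $\eta,\xi$ and has dimension $r+s$. The paths from 0 to 1 span $\beta R+\alpha\beta R$, which has dimension $2r$.

The relations show that $\xi+\alpha\beta\gamma+\beta\gamma\alpha$ is central. So is $\eta$ in Case I, and so is $\eta+(\alpha\beta\gamma)^{r-1}\alpha$ in Case II. Thus $R$ is the image of the centre.

Primitive idempotents of $A^+$ remain primitive in $A$, by Green's indecomposability theorem. Hence the basic order of $B$ is graded, with $e_0,e_1$ even. Let $P_0,P_1$ be its projective indecomposable right modules.

In type B, let $\Lambda$ be this basic order. In type A, put
$$\Lambda=\mathrm{End}(T_0\oplus P_1),\qquad T_0=(P_1^2\to P_0),$$
where $P_1^2$ is in degree 0 and the map is a minimal right $\mathrm{add}(P_1)$-approximation. The complex $T_0\oplus P_1$ is an Okuyama–Rickard tilting complex. The approximation can be chosen homogeneous, so $\Lambda$ is graded, compatibly with $Z$. The inverse mutation recovers the basic order of $B$ from $(\Lambda,e_0,e_1)$.

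Since $[T_0]=2[P_1]-[P_0]$, in both types $\Lambda$ has the decomposition rows
$$\chi_1,\chi_2:(1,0),\qquad\chi_3,\chi_4:(1,1),\qquad\psi:(0,1),\qquad\omega:(2,1).$$
Let $J$ be the set of elements of $\Lambda_{11}$ vanishing at all exceptional characters.

**Lemma 3.**

1. *$\Lambda_{11}=Ze_1$, and $\Lambda_{01}$ and $\Lambda_{10}$ are cyclic $\Lambda_{00}$-modules.*
2. *$\Lambda_{00}/\Lambda_{01}\Lambda_{10}$ is $\mathcal O$-free of rank 2.*
3. *In Case II, $\Lambda_{10}\Lambda_{01}=J$.*

*Proof.* By Nakayama's lemma, part 1 may be checked over $k$. The quotients $\Lambda_{00}/\Lambda_{01}\Lambda_{10}$ and $\Lambda_{11}/\Lambda_{10}\Lambda_{01}$ have ranks $2$ and $t-1$. For parts 2 and 3 it therefore suffices to bound the dimensions of their reductions by these numbers. In type B, all of this follows from the relations.

In type A we work over $k$, where the differential of $T_0$ is $(\beta,\alpha\beta)$. We still have $\bar\Lambda_{11}=R$. Let $\alpha'$ be the endomorphism of $T_0$ given by $\alpha$ on $P_0$ and by $(p,p')\mapsto(0,p)$ on $P_1^2$.

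A chain map whose component on $P_0$ factors through $\mathrm{add}(P_1)$ itself factors through $\mathrm{add}(P_1)$, up to homotopy. So $1$ and $\alpha'$ span the quotient in part 2.

The $R$-module $\mathrm{Hom}(T_0,P_1)$ is generated by the two projections, and $\mathrm{pr}_1=\mathrm{pr}_2\,\alpha'$. Next,
$$\mathrm{Hom}(P_1,T_0)=\{(p,p')\in R^2:\beta p+\alpha\beta p'=0\}$$
has dimension $2m$. It is generated over $R$ by $\beta'$ and $\alpha'\beta'$, where $\beta'=(\xi^t,0)$ in Case I and $\beta'=(\eta,\xi^{t-1})$ in Case II. This proves part 1.

In Case II the ideal $\bar\Lambda_{10}\bar\Lambda_{01}$ contains $\eta$ and $\xi^{t-1}$, which proves part 3. ∎

From now on, $\beta$ and $\gamma$ denote generators of $\Lambda_{01}$ and $\Lambda_{10}$.

### 4.2. Determinants

Let $\Delta_\chi\in\{\pm1\}$ be the determinant of $w$ on the simple $KA$-module with character $\chi_A$. Since $\sigma(w)=-w$, and $\chi_A(1)$ is odd in height zero,
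$$\Delta_{\chi_2}=-\Delta_{\chi_1},\qquad\Delta_{\chi_4}=-\Delta_{\chi_3}.\tag{4}$$

**Lemma 4.** *If $w$ is an involution, then $\Delta_\psi=-1$. If $w$ has order 4, then $\Delta_\psi=1$ for faithful $\psi$ and $\Delta_\psi=-1$ otherwise. In both cases $\Delta_\omega=1$.*

*Proof.* Let $\chi$ have positive height, so that $\chi_A(w)=0$. If $w^2=1$, then $\Delta_\chi=(-1)^{\chi_A(1)/2}$, and the claim follows from the heights.

Suppose $w^2=z$. Its non-real eigenvalues occur in conjugate pairs, so
$$\Delta_\chi=(-1)^{(\chi_A(1)+\chi_A(z))/4}.$$
An element $v\in\langle x\rangle$ of order 4 lies in $[D,D]$ and so has determinant 1. Hence $(\chi_A(1)+\chi_A(z)-2\chi_A(v))/4$ is even. It follows that $\Delta_\chi=(-1)^{m_vd^v_\chi/2}$. By Lemma 1, $d^v$ is $\pm2$ at the non-faithful $\psi$ and zero at the other characters of positive height. ∎

**Lemma 5.** *There are $a\in\Lambda_{00}^\times$ and $b\in\Lambda_{11}^\times$ such that $\det_\chi(a+b)=\Delta_\chi$ for every $\chi$.*

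*Proof.* Realise the derived equivalence by a bounded complex $Y$ of $A$-$\Lambda$-bimodules whose terms are finitely generated projective over $\Lambda$. The element $w$ acts on each term as a $\Lambda$-automorphism.

By Gaussian elimination, such an automorphism is a product of elementary automorphisms and diagonal automorphisms with entries in the local rings $\Lambda_{00}$ and $\Lambda_{11}$. Let $a$ and $b$ be the products of these diagonal entries, inverted in odd cohomological degrees.

Let $V_\chi$ be the simple $K\Lambda$-module affording $\chi$. Then $\det_\chi(a+b)$ is the alternating product of the determinants of $w$ on the terms of $Y\otimes_\Lambda V_\chi$. Passing to cohomology gives $\Delta_\chi^{\pm1}=\Delta_\chi$. ∎

Write $a=a^++a^-$ and $b=b^++b^-$ in homogeneous components. By (4), $\chi_1(a^+)=0$ and $\chi_1(a^-)=\pm1$. Thus $a^-$ is an odd unit, and
$$\Lambda_{00}=E\oplus Ea^-,\qquad\text{where }E=\Lambda_{00}^+.$$
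We may take $\beta,\gamma$ homogeneous and then, after multiplying by $a^-$ if necessary, even.

The values $\Delta_\psi$ are $\sigma$-invariant, so $\psi(b^+)=\Delta_\psi$. We may therefore fix an even unit $b_0\in Ze_1$ with $\psi(b_0)=\Delta_\psi$ for all $\psi$. By Proposition 2 and Lemma 4, the same $b_0$ serves for all blocks with the given $D$ and case. We likewise fix one odd element $\zeta\in Z$ whose eigenvalues $\zeta_j$ at $\chi_1,\dots,\chi_4$ lie in $2\mathcal O^\times$; it exists by (2).

### 4.3. The even order $E$

One homogeneous component of a symmetrising form of $\Lambda$ is again symmetrising, because $Z$ is local. It cannot be the odd one, because $\sigma$ fixes at least one of the $t-1$ exceptional characters. So $\Lambda$ has a $\sigma$-invariant symmetrising form $\tau=\sum\tau_\chi\chi$.

A scalar multiple $p\varepsilon_\chi$ of a primitive central idempotent lies in $Z$ exactly when $p\in\tau_\chi^{-1}\mathcal O$. Comparison with $B$ gives $\tau_{\chi_j}\in2^{-n}\mathcal O^\times$ and $\tau_\omega\in\frac14\mathcal O^\times$. The order $E$ is self-dual for $\tau$.

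**Case I.** The characters $\chi_1,\chi_3$ embed $E$ in $K^2$, with weights $2\tau_{\chi_1}$ and $2\tau_{\chi_3}$. Hence
$$E=\{(p,p')\in\mathcal O^2:p\equiv p'\bmod2^{n-1}\}.\tag{5}$$

**Case II.** The $\omega$-component of $K\Lambda_{00}$ is $M_2(K)$. Its even part is semisimple of dimension 2 and contains the image of $y=\beta\gamma$, which has rank one. So we may take the even matrices to be the diagonal ones and the odd matrices to be the antidiagonal ones.

Embed $E$ in $K^4$ using $\chi_1$, $\chi_3$ and the two diagonal entries. Then $y$ and its conjugate $y'$ by any odd unit are
$$y=(0,g,h,0),\qquad y'=(0,g,0,h),\qquad gh\ne0.$$
Lemma 3(2) gives $E=\mathcal O+Ey+Ey'$, so $E=\mathcal O[y,y']$ by Nakayama's lemma. Put $d=\gcd(g,h)$. Computing $yy'$ and $y^2-hy$ shows that $E$ has basis
$$1,\quad y,\quad y',\quad(0,gd,0,0).$$

Thus $E$ meets the second and third coordinate axes in $gd\mathcal O$ and $hd\mathcal O$. By self-duality these ideals are $2^{n-1}\mathcal O$ and $4\mathcal O$. As $n\ge4$, we obtain
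$$d\mathcal O=h\mathcal O=2\mathcal O,\qquad g\mathcal O=2^{n-2}\mathcal O.$$
The basis now shows that
$$(0,0,p,p')\in E\Rightarrow p,p'\in2\mathcal O,\qquad (p,p',0,0)\in E\Rightarrow p\equiv p'\bmod2^{n-1}.\tag{6}$$

In either case, let $u\in\Lambda_{00}$ be odd with $\chi_1(u)=1$. Apply (5) or (6) to $u\zeta$, noting that $\zeta$ vanishes at $\omega$. This gives
$$\chi_3(u)\equiv\zeta_1/\zeta_3\pmod4.\tag{7}$$

### 4.4. Uniqueness

**Case I.** By (5), $\chi_3(a^+)\in2^{n-1}\mathcal O$. By (4) and Lemma 5,
$$\pm1=\tfrac12(\Delta_{\chi_3}-\Delta_{\chi_4})=\chi_3(a^-)\chi_3(b^+)+\chi_3(a^+)\chi_3(b^-).$$
The element $b^+-b_0$ is even and supported on $\chi_3,\chi_4$. Applying $\tau$ to it gives $\chi_3(b^+)\equiv\chi_3(b_0)\pmod{2^{n-1}}$.

Put $u=\pm a^-$, with $\chi_1(u)=1$. Then $\chi_3(u)\equiv\pm\chi_3(b_0)^{-1}\pmod{2^{n-1}}$, and (7) determines the sign. By (5), the order $\Lambda_{00}=E\oplus Eu\subset K^4$ is now determined.

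The element $\beta$ is nonzero at both $\chi_3$ and $\chi_4$, so we may take it to be a matrix unit in each of these components. Then $\Lambda_{01}=\Lambda_{00}\beta$, $\Lambda_{11}=Ze_1$ and (3) determine $\Lambda$.

**Case II.** By Lemma 3(3), $b=b_0(e_1+\gamma c\beta)$ for some $c\in\Lambda_{00}$. Since $\det(1+XY)=\det(1+YX)$, we may replace $(a,b)$ by $(a(e_0+c\beta\gamma),\,b_0)$. Writing $\det_\omega$ now for the determinant on $e_0V_\omega$, we have
$$\chi_1(a)=-\chi_2(a)=\pm1,\quad \chi_3(a)=-\chi_4(a)=\pm\chi_3(b_0)^{-1},\quad \det\nolimits_\omega a=\omega(b_0)^{-1}.$$

The first two coordinates of $a^+$ vanish. By (6),
$$\det\nolimits_\omega a^-=\det\nolimits_\omega a-\det\nolimits_\omega a^+\equiv\omega(b_0)^{-1}\pmod4.$$
Multiplying $a^-$ by a suitable element $\pm(1,1,1+4p,1)$ of $E$, we obtain an odd unit $u$ with
$$\chi_1(u)=1,\qquad\chi_3(u)=\pm\chi_3(b_0)^{-1},\qquad\det\nolimits_\omega u=\omega(b_0)^{-1}.$$
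Again (7) determines the sign.

Next we normalise $\nu=\gamma\beta$. In the coordinates $(\chi_3,\omega)$, the lattice $J^+=\gamma E\beta$ is spanned by $(g,h)$, $(g^2,h^2)$ and $(g^2,0)$. We have $\nu=(g,h)$ and $\nu^2-h\nu=(g(g-h),0)$, and $g-h$ divides $g$. Hence $J^+=Z^+\nu$. The module $J^+$ depends only on $(Z,\sigma)$, and $Z^+$ is local. Multiplying $\beta$ by a unit of $Z^+$, we can therefore make $\nu$ equal to a generator chosen in advance.

The tuple $(e_0,e_1,u,\beta,\gamma)$ is now determined up to conjugacy in every simple component of $K\Lambda$. This is immediate except at $\omega$. There, choose $0\ne p\in e_1V_\omega$. Then
$$\gamma\beta p=hp,\qquad\gamma u\beta p=0,\qquad u^2\beta p=-(\det\nolimits_\omega u)\,\beta p.$$
The middle equation holds because $\gamma u\beta$ is odd, and the last because $u$ is antidiagonal. So $p,\beta p,u\beta p$ is a basis in which all five matrices are prescribed.

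Since $\Lambda$ is generated by $Z$ and this tuple, it is determined.

In both cases, Proposition 2 now shows that $(\Lambda,e_0,e_1)$ depends only on $D$ and the case. By §4.1, this triple and the type (A or B) determine the basic order of $B$. This proves Theorem B. ∎

## 5. Three simple modules: lifting

Lifts in this case were studied by Lange [La], and we claim no novelty for the uniqueness argument below. We include it to obtain exactly the statement we need.

**Proposition 6.** *Two blocks in Case III that are Morita equivalent over $k$ are Morita equivalent over $\mathcal O$.*

*Proof.* By [Ho], $\bar B$ is derived equivalent to $\bar\Lambda=SD(3K)^{t,2,1}$. This algebra has arrows $a_j:j\to j+1$ and $b_j:j+1\to j$ for $j\in\mathbb Z/3$, with relations
$$b_jb_{j-1}=0,\qquad a_{j+1}a_{j+2}=(b_ja_j)^{m_j-1}b_j,\qquad(m_0,m_1,m_2)=(t,1,2).$$
Its Cartan numbers are $c_{j,j+1}=m_j$ and $c_{jj}=m_{j-1}+m_j$, and $a_0a_1a_2\neq0$.

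The elements $a_jb_j+b_ja_j$ are central, and every nonzero path equals one alternating in a single pair $a_j,b_j$. Let $\Lambda$ be the lift arising from $B$, and lift the $a_j$ to it. Then $\Lambda_{jj}=Ze_j$ and $\Lambda_{j,j+1}=Za_j$.

Each vertex gives a triple $(p_1,p_2,p_3)$ of coordinates of $f_1,f_2,f_3$, with even sum. The Cartan matrix is the Gram matrix of these triples for the form $p_1^2+2p_2^2+tp_3^2$. Up to signs of coordinates, the triple of norm 3 is $(1,1,0)$. The norms and inner products then force the other two to be $(1,0,1)$ and $(0,1,1)$.

So the decomposition matrix is determined, and Proposition 2 determines $Z$. All decomposition numbers are at most 1, and exactly one character $\chi$ involves all three vertices.

The product $a_0a_1a_2$ is supported on $\chi$ and has nonzero reduction. It therefore generates $Ze_0\cap K\varepsilon_\chi e_0$. After rescaling $a_0$, it equals a generator chosen in advance. This determines $(a_0,a_1,a_2)$ up to diagonal conjugation in the $\chi$-component. In any other component at most one $a_j$ is nonzero, and the decomposition matrix says which. By (3), $\Lambda$ is determined together with its idempotents.

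By [EJR], every basic tilting complex over $\bar\Lambda$ is obtained from $\bar\Lambda$ by iterated mutation. So it is fixed, up to isomorphism, by any automorphism fixing the $e_j$. If we use corresponding tilting complexes for our two blocks, their basic orders are therefore endomorphism rings of two lifts to $\Lambda$ of the same tilting complex. These lifts are isomorphic by [Ri]. ∎

## 6. Three simple modules: which algebras occur

This section concerns Morita classes over $k$, so we may enlarge $\mathcal O$. We start from the following result, which uses CFSG.

**Proposition 7** (Macgregor [Mac, §§4–5]). *Every block in Case III is Morita equivalent over $k$ to one of the following.*

(a) *The block of defect 4 of $M_{11}$ or $HN$, which is of type $SD(3B)_1$ or $SD(3D)$.*

(b) *The block of defect 4 of the Monster, which is of type $SD(3B)_2$ or $SD(3C)_{2,1}$.*

(c) *A block $B\subseteq\mathcal E_2(G,s)$, where $G=\mathbf G^F$ has type $A$, $G_2$, $E_6$ or $E_8$ over $\mathbb F_q$ and $s$ has odd order, with the following properties.*

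- *For some sign $\epsilon$ we have $q\equiv-\epsilon\pmod4$, and $C^\circ_{\mathbf G^*}(s)^F$ has a factor of type $A_2(\epsilon Q)$, where $Q$ is an odd power of $q$.*
- *The Jordan correspondents of the characters in $\mathrm{Irr}(B)\cap\mathcal E(G,s)$ lie over the characters $\rho\otimes\phi$. Here $\rho$ is a fixed unipotent character of the remaining factor, and all three unipotent characters $\phi$ of $A_2(\epsilon Q)$ occur. The degrees are $N$, $NQ(Q+\epsilon)$ and $NQ^3$, for some $N$.*
- *$B$ is of type $SD(3B)_1$ or $SD(3D)$ if $\epsilon=1$, and of type $SD(3A)_1$ or $SD(3C)_{2,2}$ if $\epsilon=-1$.*

We exclude $SD(3B)_1$, $SD(3C)_{2,2}$ and $SD(3C)_{2,1}$. In this section, $S_j$ and $P_j$ denote the simple and projective indecomposable modules over $k$.

### 6.1. The algebra $SD(3B)_1$

This algebra has a loop $\alpha$ at 1 and arrows $\beta:1\to0$, $\gamma:0\to1$, $\delta:0\to2$, $\eta:2\to0$. Its relations are
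$$\alpha\beta=\gamma\alpha=\beta\gamma=0,\quad\delta\eta\delta=\gamma\beta\delta,\quad\eta\delta\eta=\eta\gamma\beta,\quad\alpha^t=\beta\delta\eta\gamma.$$
In a block of this type, $S_2$ is the reduction of $\omega$. The algebra $\mathrm{End}(P_2)$ has basis $1,\eta\delta,(\eta\delta)^2$.

Consider the complex
$$P_2\xrightarrow{\ \delta\ }P_0\xrightarrow{\ \delta\eta+\gamma\beta\ }P_0\xrightarrow{\ \eta\ }P_2.$$
The terms have dimensions $6,8,8,6$ and the maps have ranks $5,3,5$. So it is exact at the two middle terms, with kernel and cokernel $S_2$ at the ends. Thus **$S_2$ is periodic**.

*Remark.* The arXiv version of [Mac] assigns $\mathrm{PSL}_3(q)$, for $q\equiv3\pmod 4$, to $SD(3B)_1$. With Erdmann's presentations the correct family is $SD(3D)$. This follows from §6.2, but can also be checked directly. The permutation module on projective points is $W=k\oplus S_2$. Shapiro's lemma gives $\dim H^1(G,W)=1$ and $\dim\mathrm{Ext}^1(W,W)=3$. Hence $\mathrm{Ext}^1(S_2,S_2)\ne0$, so there is a loop at vertex 2.

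### 6.2. Groups of Lie type

Let $B$ be as in (c). Choose $\chi\in\mathrm{Irr}(B)\cap\mathcal E(G,s)$ of degree $NQ(Q+1)$ if $\epsilon=1$, and of degree $N$ if $\epsilon=-1$. Let $Y$ be a lattice affording $\chi$. We use standard properties of Lusztig series and Jordan decomposition [CE, DM].

The corresponding $\phi$ occurs in the Deligne–Lusztig character of a maximally split torus of the $A_2$-factor. That torus has $\mathbb F_q$-rank 2 if $\epsilon=1$, and rank 1 if $\epsilon=-1$. The character $\rho$ also occurs in some Deligne–Lusztig character.

Jordan decomposition preserves these multiplicities up to sign. So $\chi$ occurs in some $R_{\mathbf T}^{\mathbf G}(\theta)$, where $\mathbf T$ contains a split torus $\mathbf S$ of rank 2 or 1 respectively.

Put $L=C_{\mathbf G}(\mathbf S)^F$ and $V=O_2(\mathbf S^F)$. By transitivity of Lusztig induction, the Harish-Chandra restriction $X={}^*R^G_L(Y)$ is nonzero. It is a direct summand of $Y|_L$, because $q$ is odd. Its constituents lie in Lusztig series of elements of odd order, so the central 2-subgroup $V$ of $L$ acts trivially on $X$.

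**Suppose $\epsilon=1$.** Since $4\mid Q+1$, we have $\chi=\omega$, and hence $\bar Y=S_2$. The restriction of $S_2$ to the Klein four group $V$ has a trivial summand, so $S_2$ is not periodic. By §6.1, $B$ has type $SD(3D)$.

**Suppose $\epsilon=-1$,** and assume that $B$ has type $SD(3C)_{2,2}$. Then $\omega(1)=NQ(Q-1)>\chi(1)$. So the row of $\chi$ is $(1,0,0)$ or $(0,1,0)$, and $\bar Y$ is simple.

The other characters involving $\bar Y$ either have height one or have degree $N(Q^2-Q+1)$. By the list of degrees in (c), none of them lies in $\mathcal E(G,s)$.

All constituents of $R_L^G(X)$ lie in $\mathcal E(G,s)$, and $\chi$ is one of them. As $\chi$ shares no modular constituent with the others, the $\chi$-isotypic part of this lattice is a direct summand. It is a direct sum of copies of $Y$, because $\bar Y$ is simple.

Now $R_L^G(X)$ is a summand of $\mathrm{Ind}_L^GX$. Hence some indecomposable summand $X'$ of $X$ satisfies both $Y\mid\mathrm{Ind}_L^GX'$ and $X'\mid Y|_L$. So $X'$ and $Y$ have a common vertex. It is a defect group, since $\chi$ has height zero.

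Every vertex of $X'$ contains $V$ in its centre. But $|V|=(q-1)_2\ge4$, whereas $|Z(D)|=2$. This contradiction shows that $B$ has type $SD(3A)_1$.

### 6.3. Local structure of the sporadic blocks

Let $G$ be $M_{11}$, $HN$ or the Monster, and let $B$ be its block of defect 4. Group-theoretic data are taken from the Atlas [At].

**Lemma 8.** *There is a maximal $B$-Brauer pair $(D,e)$ and a subgroup $C\le G$ such that $C_G(D)=\langle z\rangle\times C$ and $e$ is a real block of defect zero of $C$.*

*Proof.* For $M_{11}$, take $C=1$.

The group $HN$ contains $C\times\mathrm{PSU}_3(5)$, with $C$ dihedral of order 10. Let $D$ be a Sylow 2-subgroup of the second factor. Elements of order 8 in $HN$ have centralisers of order at most 80, so $C_G(x)=\langle x\rangle\times C$.

In the Monster, take $h$ in class $13A$. Let $D$ be a Sylow 2-subgroup of $C_G(h)=13\times\mathrm{PSL}_3(3)$. As $x$ centralises $h$, it lies in class $8C$. Hence $|C_G(x)|=8\,|{}^2F_4(2)'|$, and $C_G(z)$ is the double cover of the Baby Monster.

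The Baby Monster contains $\mathrm{Sym}(4)\times{}^2F_4(2)$, and its Sylow 13-subgroups have order 13 and centraliser $13\times\mathrm{Sym}(4)$. So $D/\langle z\rangle$ centralises a copy of ${}^2F_4(2)'$. This group is perfect with trivial Schur multiplier, so it lifts to an isomorphic subgroup $C$ centralising $D$. Comparing orders gives $C_G(x)=\langle x\rangle\times C$ again.

In both groups it follows that $C_G(D)=\langle z\rangle\times C$. The group $C$ has a real character of defect zero, of degree 2 or 2048 respectively. Let $e$ be its block. By Brauer's third main theorem, $(D,e)$ belongs to a non-principal block of $G$. By [Ld], $B$ is the only non-principal block of positive defect. ∎

Let $X$ be the simple $kCe$-module, and put $N=N_G(D)$. Since $\mathrm{Aut}(D)$ is a 2-group, $N_G(D,e)=D\times C$. Let $M$ be the Green correspondent in $G$ of the indecomposable module $\mathrm{Ind}_{D\times C}^N(k\otimes X)$.

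The next lemma is a block version of Fong's lemma. It and Lemma 10 use ideas on invariant forms and involutions due to Gow–Willems [GW] and Murray [Mu].

**Lemma 9.** *Every self-dual simple $\bar B$-module $S$ of height zero is isomorphic to $M$.*

*Proof.* Write $eS=Y\otimes X$ for a $kD$-module $Y$. The module $S$ has vertex $D$. By the Green and Fong–Reynolds correspondences, $Y$ has exactly one indecomposable summand $Y_0$ with vertex $D$, and $\mathrm{Ind}_{D\times C}^N(Y_0\otimes X)$ is the Green correspondent of $S$.

Inducing to $G$ and comparing 2-parts of dimensions shows that $\dim Y_0$ is odd. The other summands of $Y$ have even dimension, so $\dim Y$ is odd.

The invariant bilinear forms on the self-dual simple modules $S$ and $X$ are symmetric. As $e$ is real, the form on $S$ is nondegenerate on $eS$. Hence $Y$ has a nondegenerate $D$-invariant symmetric form $\langle\ ,\ \rangle$.

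There is a unique $y_0\in Y$ such that $\langle y,y\rangle=\langle y_0,y\rangle^2$ for all $y$, and it is fixed by $D$. We have $y_0\ne0$, since nondegenerate alternating spaces have even dimension. For the same reason, applied to $y_0^\perp/ky_0$, we have $\langle y_0,y_0\rangle\ne0$. So $ky_0$ is a trivial direct summand of $Y$. Thus $Y_0\cong k$. ∎

### 6.4. The Monster

The block $B$ is real. Under either candidate decomposition matrix its simple modules have distinct dimensions, so they are all self-dual.

In type $SD(3C)_{2,1}$, the rows $(1,0,0)$ and $(0,1,0)$ give two non-isomorphic simple modules of height zero. This contradicts Lemma 9. Hence $B$ has type $SD(3B)_2$. The dimensions stated in the introduction now follow from the character degrees listed in [Mac].

### 6.5. The groups $M_{11}$ and $HN$

For any finite group $G$, let $G$ act by conjugation on $\Omega=\{g\in G:g^2=1\}$. For a projective $kG$-module $P$, let $\mathcal T(P)$ be the space of invariant symmetric bilinear forms on $P$, modulo those of the form $c+c^{\mathsf T}$ with $c$ invariant.

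**Lemma 10.** *There is a semilinear bijection $\mathcal T(P)\to\mathrm{Hom}_{kG}(P,k\Omega)$, natural in $P$.*

*Proof.* Send a form $b$ to the homomorphism
$$p\mapsto\sum_{g\in\Omega}b(gp,p)^{1/2}\,g.$$
This is a natural transformation of additive functors, so it suffices to treat $P=kG$. An invariant form on $kG$ is given by the function $g\mapsto b(g,1)$. It is symmetric exactly when this function is invariant under inversion. It has the form $c+c^{\mathsf T}$ exactly when the function also vanishes on $\Omega$. ∎

Now let $G$ be $M_{11}$ or $HN$, and assume that $B$ has type $SD(3B)_1$. Its simple modules are self-dual, and Lemma 9 gives $S_0\cong M$.

**Step 1: $S_0\oplus S_0$ is a direct summand of $k\Omega$.** Lemma 10 for $C$ shows that $X$ is a summand of $k[\Omega\cap C]$. The set $\Omega\cap C_G(D)=\langle z\rangle\times(\Omega\cap C)$ is $N$-stable and fixed pointwise by $D$. So $k\Omega|_N$ has two summands isomorphic to the Green correspondent of $M$. The Burry–Carlson–Puig theorem gives the claim.

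**Step 2: forms on $P_0$ and $P_2$.** The characters of the lifts of $P_0$ and $P_2$ are multiplicity-free. Their constituents have degrees among $1,11,44,45,55$ for $M_{11}$, and among
$$214016,\quad1575936,\quad2985984,\quad3200000,\quad4561920$$
for $HN$. All have Frobenius–Schur indicator $+1$ [At]. So every invariant bilinear form on either lift is symmetric. Since invariant forms on projective modules lift, the same holds for $P_0$ and $P_2$.

Fix a nondegenerate invariant form on each. Then $\mathcal T(P_j)$ is identified with $\mathrm{End}(P_j)$ for $j=0,2$. Pull-back along a homomorphism $f$ becomes $a\mapsto f^*af$, where $f^*$ is the adjoint of $f$.

**Step 3: the contradiction.** Let $f:P_2\to P_0$ be given by $\delta$. The quiver shows that $\mathrm{Hom}(P_2,P_0)=\mathrm{End}(P_0)f$. Taking adjoints gives $\mathrm{Hom}(P_0,P_2)=f^*\mathrm{End}(P_0)$. Hence
$$\mathcal T(f):\mathrm{End}(P_0)\to\mathrm{End}(P_2),\qquad a\mapsto f^*af,$$
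has image $\mathrm{rad}\,\mathrm{End}(P_2)$, of dimension 2. As $\dim\mathrm{End}(P_0)=4$, its kernel has dimension 2.

Under Lemma 10 this kernel consists of the maps $P_0\to k\Omega$ killed by composition with $f$. It contains $\mathrm{Hom}(P_0,S_0\oplus S_0)$, and so equals it. Because $S_0\oplus S_0$ is a direct summand and $\mathrm{Hom}(P_2,S_0)=0$, no nonzero element of the kernel factors through $P_2$.

On the other hand, $f^*$ is $\eta$ times a unit. So $\pi=f^*f$ generates $\mathrm{rad}\,\mathrm{End}(P_2)$, and $\pi^2\ne0=\pi^3$. Consider $a=f\pi f^*=\mathcal T(f^*)(\pi)$.

- It corresponds to a map $P_0\to k\Omega$ that factors through $P_2$.
- It lies in the kernel, because $f^*af=\pi^3=0$.
- It is nonzero, because a symmetrising form takes the same value on $a$ as on the nonzero socle element $\pi^2$.

This is a contradiction. Hence both blocks have type $SD(3D)$.

## 7. Proofs of Theorem A and Corollary C

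A tame block with one simple module is nilpotent, and so is Morita equivalent to $\mathcal OD$ by [P1].

Let $D$ be semidihedral. By [Mac], the decomposition matrices that occur with two simple modules are exactly those of the four blocks with two simple modules listed in Theorem A, with $SD(2B)_1$ occurring only for $n=4$. By Theorem B, each gives a single class over $\mathcal O$.

With three simple modules, Section 6 leaves only $SD(3A)_1$, $SD(3D)$ and, for $n=4$, $SD(3B)_2$. It also shows that these are realised by $\mathrm{PSU}_3(q)$, $\mathrm{PSL}_3(q)$ and the Monster. For given $n$, each family consists of a single algebra. By Proposition 6, each gives a single class over $\mathcal O$.

The listed blocks are distinguished over $k$ by their Cartan matrices. This proves Theorem A.

Let $D$ be quaternion. For two simple modules, the two decomposition matrices are realised by the groups $2.\mathrm{PGL}_2(q)$, and Theorem B applies. For three simple modules, the classes over $k$ are given in [Mac], and each corresponds to a single class over $\mathcal O$ by [E2]. This gives the list in Corollary C.

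Blocks with dihedral or Klein four defect groups, or with defect group $Q_8$, are Morita equivalent over $k$ to principal blocks by [Er, Mac]. By [KLS], the last two classes of Theorem A contain no principal block. This proves the final assertion of Corollary C. ∎
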